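\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\CPI}{C_{\mathrm{PI}}}
\newcommand{\eps}{\varepsilon}

\title{Understanding Critical Slowing Down:\\
Quasi-Polynomial Mixing for the Three-Dimensional Ising Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

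\begin{document}
\maketitle

\begin{abstract}
Glauber dynamics for the Ising model is predicted to slow down only
polynomially at the critical temperature. This is a theorem in dimension two
and in dimensions five and higher. In dimension three, the available methods
give only $\exp(O(n))$ for the mixing time on a cube of side $n$.

We prove that the three-dimensional dynamics mixes in time $n^{O(\log n)}$ at
the critical temperature, from every initial state, with free or plus boundary
conditions. The result holds for every finite subset of $\Z^d$, $d\geq3$,
uniformly in $\beta\leq\beta_c$. We also show that the infinite-volume
relaxation time at $\beta=\beta_c-\eps$ is at most $\exp(O(\log^2(1/\eps)))$.
It follows that simulated annealing reaches the critical point with
quasi-polynomial action.

The proof needs no crossing estimates and no exact critical exponents. We show
that single-site updates can imitate the flip of an arbitrary random-cluster
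component, unless some subgraph has exactly one large cluster with overwhelming
probability. We then show that such a cluster keeps a canonical identity in
every larger graph. A monotone dynamics on the translates of these clusters
leads to a volume contradiction whenever the susceptibility is polynomially
bounded.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Ising model at inverse temperature $\beta$ gives a spin configuration
$\sigma\in\{\pm1\}^\Lambda$ a probability proportional to
$\exp(\beta\sum_{u\sim v}\sigma_u\sigma_v)$. The basic way to sample it is
Glauber dynamics, which resamples one spin at a time. One may run this chain at
the target temperature, or lower the temperature gradually, as in simulated
annealing.

He, Jiang, Lei, Wang, and Zhang~\cite{HJLWZ26} showed that the cost of
annealing is controlled by the \emph{action} of the path of distributions, and
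that Poincar\'e inequalities along the path bound the action. On the complete
graph, they proved that the Ising model has polynomial action even across its
phase transition. Their argument reduces a configuration to the absolute value
of its magnetization. A lattice offers no such reduction. At the critical point
$\beta_c$ of $\Z^d$, correlated regions of all sizes are present together, and
any of these scales might contain a bottleneck. The physically central case is
the following:
\begin{quote}
\emph{How long does a local Markov chain need to equilibrate the
three-dimensional Ising model at its critical temperature?}
\end{quote}

The predicted answer on a cube of side $n$ is $n^{z}$ updates per site, with
$z\approx2.02$~\cite{Has20}. Two methods give rigorous polynomial bounds in
other dimensions. In dimension two, Lubetzky and Sly~\cite{LS12} use planar
crossing estimates, which are not available in dimension three. Bauerschmidt
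and Dagallier~\cite{BD24} prove a bound of the form
\begin{equation}\label{eq:BD}
  \text{relaxation time}\ \leq\ \exp\Big(O\Big(1+\int_0^\beta\chi(s)\,ds\Big)\Big),
\end{equation}
where $\chi$ is the susceptibility. This is polynomial when
$\chi(\beta)=O((\beta_c-\beta)^{-1})$, as is the case for $d\geq5$. In dimension
three, $\chi$ is believed to diverge like $(\beta_c-\beta)^{-1.24}$, so
\eqref{eq:BD} would remain stretched exponential even if the exact exponent
were known.

We give an argument in which the susceptibility enters only through its
logarithm. Any polynomial bound on $\chi$ is then enough, and such a bound has
been known since the 1980s.

\subsection{Main results: at and near the critical point}

Time is continuous throughout, and each spin is updated at rate one.

\begin{theorem}[Mixing at the critical point, informal]\label{thm:intro-critical}
Let $d\geq3$ and $\beta\leq\beta_c$. On every set of $N$ vertices of $\Z^d$,
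with free or plus boundary conditions, Glauber dynamics mixes from every
initial state in time $N^{O(\log N)}$.
\end{theorem}

\begin{theorem}[Relaxation near the critical point, informal]\label{thm:intro-near}
Let $d\geq3$. At $\beta=\beta_c-\eps$, Glauber dynamics on $\Z^d$ has spectral
gap at least $\exp(-O(\log^2(1/\eps)))$.
\end{theorem}

Theorems~\ref{thm:finite} and~\ref{thm:infinite} give the precise versions, and
Corollary~\ref{cor:annealing} gives the consequence for annealing. To our
knowledge, these are the first quasi-polynomial bounds in dimension three. They
exclude the stretched-exponential slowdown that \eqref{eq:BD} leaves possible.
Table~\ref{tab:bounds} shows the comparison. For $d\geq4$, the estimate
\eqref{eq:BD} is already at least as good as ours.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{@{}lll@{}}
\toprule
& \textbf{Cube of side $n$ at $\beta_c$} & \textbf{Infinite volume at $\beta_c-\eps$}\\
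\midrule
$d\geq5$, from \cite{BD24} & $n^{O(1)}$ & $\eps^{-O(1)}$\\
$d=4$, from \cite{BD24} & $n^{O(\log n)}$ & $\exp(O(\log^2(1/\eps)))$\\
$d=3$, from \cite{BD24} & $\exp(O(n))$ & $\exp(O(1/\eps))$\\
$d=3$, this paper & $n^{O(\log n)}$ & $\exp(O(\log^2(1/\eps)))$\\
\bottomrule
\end{tabular}
\caption{Upper bounds on the relaxation time. The first three rows insert the
known susceptibility bounds into \eqref{eq:BD}.}
\label{tab:bounds}
\end{table}

We do not prove the predicted polynomial bound. Our argument loses a polynomial
factor at each of $\log N$ scales. It also does not cover periodic boundary
conditions or boundary conditions with both signs.

\subsection{A structural theory of bottlenecks}

The proof uses the random-cluster representation, in which one samples a random
subgraph and gives each of its clusters a random sign. It has three parts.

\paragraph{Rigid sets.}
A chain that may flip clusters of every size mixes in polynomial time, by a
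theorem of Guo and Jerrum~\cite{GJ18}. Glauber dynamics can flip clusters of
size one. We compare the two by doubling the allowed size. To flip a cluster of
size about $2k$, we freeze a random collection of the other clusters, so that
it becomes the only large cluster left. We then move the remaining edges until
the cluster falls apart. This succeeds unless the unfrozen set is
\emph{rigid}, meaning that its random-cluster measure has exactly one large
cluster with probability very close to one. Theorem~\ref{thm:criterion} shows
that a domain without rigid subsets satisfies a quasi-polynomial Poincar\'e
inequality.

\paragraph{Markers.}
A rigid set behaves like a small piece of the ordered phase, so it should not
exist at criticality. The difficulty is that its shape is arbitrary and its
large cluster may be very sparse. Moreover, in a larger graph that cluster is
surrounded by many other clusters of comparable size. Theorem~\ref{thm:marker}
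shows that it can still be recognized. There is an increasing property of vertex
sets, which we call a \emph{marker}, that with high probability holds for
exactly one cluster of the larger graph. The proof applies Harris's inequality
to the randomness inside a monotone coupling.

\paragraph{Counting markers.}
Translating one marker gives a marker at every lattice site. If the
susceptibility is polynomially bounded, each of them is separated from all
lexicographically later ones with inverse-polynomial probability, and likewise
from all earlier ones. Theorem~\ref{thm:count} shows that the lattice has no
room for so many separable markers. We let two families of clusters compete for
territory, and transfer the markers from one family to the other one at a time.
Each transfer moves a large number of vertices in the same direction, although
only a constant number of vertices per marker is available.

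\subsection{Related work and organization}

\paragraph{Related work.}
The closest results are \cite{LS12} and \cite{BD24}, discussed above. Both
allow arbitrary boundary conditions; the latter uses the correlation inequality
of Ding, Song, and Sun~\cite{DSS23}. Polynomial mixing with plus boundary
conditions is conjectured in every dimension and at every
temperature~\cite{LMST13}. In the planar low-temperature phase, Lubetzky,
Martinelli, Sly, and Toninelli~\cite{LMST13} proved the bound $n^{O(\log n)}$,
and Ganguly and Gheissari~\cite{GG26} recently made it polynomial.

Jerrum and Sinclair~\cite{JS93} gave a polynomial-time algorithm for the
ferromagnetic Ising partition function at all temperatures. Building on it, Guo
and Jerrum~\cite{GJ18} proved rapid mixing of the random-cluster dynamics and,
through Ullrich's comparison~\cite{Ull14}, of the Swendsen--Wang chain. These
chains are nonlocal in the spins and remain fast where Glauber dynamics is
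exponentially slow. Galanis and \v Stefankovi\v c~\cite{GS26} imitate the flips
of small disagreement clusters by single-site moves on random regular graphs.

Several of our tools come from percolation theory. The random set that freezes
clusters is a ghost field in the sense of Aizenman and Barsky~\cite{AB87}, and
our use of it resembles a localization scheme~\cite{CE22}. Sampling a monotone
measure along a decision tree appears in \cite{DRT19}. The chain that
alternately resamples two families of clusters is due to van den Berg,
H\"aggstr\"om, and Kahn~\cite{BHK06}. Our counting argument was guided by a
superadditivity inequality for separated terminals used by Kozma and
Nitzan~\cite{KN24}. The passage to infinite volume follows Martinelli and
Olivieri~\cite{MO94}.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation and states the results that we quote.
Sections~\ref{sec:flips}, \ref{sec:markers}, and~\ref{sec:count} prove the three
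structural theorems and can be read independently.
Section~\ref{sec:critical} combines them. Appendix~\ref{app:infinite} contains
the infinite-volume argument.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

We fix $d\geq3$. The letters $C$ and $c$, when used as constants, denote
positive numbers that depend only on $d$ and may change from line to line. Write
$\Lambda_L=[-L,L]^d\cap\Z^d$. For $U\subseteq\Z^d$, let $E(U)$ be the set of
nearest-neighbor edges with both ends in $U$. We always assume
$0\leq\beta\leq\beta_c$. Since $\beta_c$ is at most its planar value, we have
$\beta<1/2$.

\subsection{Glauber dynamics and Poincar\'e inequalities}

Let $\Lambda\subset\Z^d$ be finite and let $h:\Lambda\to\{0,1,\dots,2d\}$. We
consider the measure
\[
  \mu(\sigma)\propto\exp\Big(\beta\sum_{\{u,v\}\in E(\Lambda)}\sigma_u\sigma_v
  +\beta\sum_{v\in\Lambda}h_v\sigma_v\Big),\qquad\sigma\in\{\pm1\}^\Lambda .
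\]
Free boundary conditions correspond to $h=0$. Plus boundary conditions
correspond to letting $h_v$ be the number of neighbors of $v$ outside $\Lambda$.
The Dirichlet form of heat-bath Glauber dynamics is
\[
  \cE(f,f)=\sum_{v\in\Lambda}\E_\mu\Var_\mu(f\mid\sigma_{\Lambda\setminus\{v\}}).
\]
The Poincar\'e constant $\CPI$, or relaxation time, is the least number such
that $\Var_\mu f\leq\CPI\,\cE(f,f)$ for every $f$. Since
$\min_\sigma\mu(\sigma)\geq e^{-C|\Lambda|}$, the time needed to reach
total-variation distance $\tau$ from the worst initial state satisfies
\begin{equation}\label{eq:mix}
  t_{\mathrm{mix}}(\tau)\leq\CPI\big(C|\Lambda|+\log(1/\tau)\big);
\end{equation}
see \cite{LP17}. If $\beta\leq1/(4d)$, then $2d\tanh\beta\leq1/2$, and path
coupling gives $\CPI\leq2$. In Sections~\ref{sec:flips}--\ref{sec:count} we may
therefore assume $\beta\geq1/(4d)$.

\subsection{The random-cluster representation}

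On a finite graph with edge parameters $p_e$, the random-cluster measure gives a
set $\omega$ of \emph{open} edges a probability proportional to
$2^{\kappa(\omega)}\prod_{e\in\omega}p_e\prod_{e\notin\omega}(1-p_e)$. Here
$\kappa(\omega)$ is the number of \emph{clusters}, that is, vertex sets of
connected components. For finite $U\subset\Z^d$, let $\phi_U$ be this measure on
$(U,E(U))$ with $p_e=p=1-e^{-2\beta}$. Note that $1-p\geq e^{-1}$. We use three
standard properties~\cite{Gri06}.

\begin{enumerate}
\item[(P1)] Let $U\subseteq W$, $F\subseteq E(W)$, $e\in E(U)\setminus F$, and
$\zeta\subseteq\omega$. Then
\[
 \frac p2\leq\phi_U\big(e\text{ open}\mid\zeta\text{ on }F\cap E(U)\big)
 \leq\phi_W\big(e\text{ open}\mid\omega\text{ on }F\big)\leq p .
\]
\item[(P2)] Given that all edges between $A\subseteq U$ and $U\setminus A$ are
closed, the configurations on $A$ and on $U\setminus A$ are independent, with
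laws $\phi_A$ and $\phi_{U\setminus A}$.
\item[(P3)] Add to $\Lambda$ a vertex $\mathfrak g$, joined to each $v$ with
$h_v>0$ by an edge of parameter $1-e^{-2\beta h_v}$. Sample $\omega$ from the
random-cluster measure of this graph. Give the cluster of $\mathfrak g$ the sign
$+1$, and give the other clusters, which we call \emph{free}, independent
uniform signs. The resulting $\sigma$ has law $\mu$.
\end{enumerate}

Let $\xi$ be a family of independent uniform variables indexed by the edges.
Sampling the edges in a fixed order with these variables gives, by (P1), a
\emph{monotone coupling} $\omega^W(\xi)\sim\phi_W$ in which $\omega^W(\xi)$
increases with $W$.

A family $\cB$ of vertex sets is \emph{increasing} if it is closed under taking
supersets. Put
\[
  r_\cB(W)=\phi_W(\text{some cluster belongs to }\cB).
\]

\begin{lemma}[Removing vertices]\label{lem:remove}
Let $\cB$ be increasing and contain no set with fewer than two elements. If
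$W'\subseteq W$, then
\[
  r_\cB(W')\leq r_\cB(W),\qquad
  1-r_\cB(W')\leq e^{2d|W\setminus W'|}\big(1-r_\cB(W)\big).
\]
\end{lemma}

\begin{proof}
The monotone coupling gives the first inequality. By (P1), with
$\phi_W$-probability at least $e^{-2d|W\setminus W'|}$ all edges meeting
$W\setminus W'$ are closed. The vertices of $W\setminus W'$ are then singleton
clusters, and (P2) gives the second inequality.
\end{proof}

\subsection{Two quoted results}

The first is the polynomial relaxation time of the single-edge random-cluster
dynamics, written as a Poincar\'e inequality. It was proved in \cite{GJ18} for
constant $p_e$ and in \cite{FGW23} for edge-dependent $p_e$.

\begin{theorem}[Guo--Jerrum; Feng--Guo--Wang]\label{thm:GJ}
Let $\phi$ be the random-cluster measure of a graph with at most $n$ vertices,
$n\geq2$, and with all $p_e\in[1-e^{-1/(2d)},1-e^{-2d}]$. Every function $F$
satisfies
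\[
  \Var_\phi F\leq n^C\sum_e\E_\phi\big(F(\omega\cup\{e\})-F(\omega)\big)^2 .
\]
\end{theorem}

The second concerns the susceptibility
$\chi(\beta)=\sum_{x\in\Z^d}\langle\sigma_0\sigma_x\rangle_\beta\geq1$ of the
infinite-volume measure. By (P3) and monotonicity, the cluster of any vertex has
expected size at most $\chi(\beta)$ under every $\phi_U$.

\begin{theorem}[Aizenman--Graham; Fr\"ohlich--Simon--Spencer]\label{thm:chi}
For $d\geq3$ and $\beta<\beta_c$, we have $\chi(\beta)\leq C(\beta_c-\beta)^{-2}$.
\end{theorem}

This is the classical bound $\gamma\leq2$ on the susceptibility exponent. With
$B=\sum_x\langle\sigma_0\sigma_x\rangle_\beta^2$, the infrared
bound~\cite{FSS76} gives $B\leq C\sqrt\chi$. The Aizenman--Graham
inequality~\cite{AG83} gives $d\chi/d\beta\geq c\chi^2/B$ when $B/\chi$ is
small, and one integrates up to $\beta_c$. Any other exponent in place of $2$
would serve equally well below.

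\section{Cluster Flips: The Basic Building Block}\label{sec:flips}

This section reduces the Poincar\'e inequality to a static property of the
measures $\phi_U$.

\begin{definition}[Rigid set]
A finite set $U\subset\Z^d$ is \emph{$\delta$-rigid} if there is an integer
$k\geq1$, called its threshold, such that
\[
  \phi_U(\text{exactly one cluster has more than $k$ vertices})>1-\delta .
\]
\end{definition}

\begin{theorem}[Only rigid sets obstruct mixing]\label{thm:criterion}
Let $|\Lambda|=N\geq2$ and $\delta\in(0,1)$. If no subset of $\Lambda$ is
$\delta$-rigid, then $\CPI\leq(N/\delta)^{C\log N}$ for every $h$.
\end{theorem}

Let $(\omega,\sigma)$ be as in (P3), and let $\sigma^A$ be $\sigma$ with the
spins of $A$ reversed. The Dirichlet form for flipping clusters of size at most
$k$ is
\[
  \cD_k(f)=\frac14\,\E\sum_{A\text{ free cluster},\ |A|\leq k}
  \big(f(\sigma^A)-f(\sigma)\big)^2 .
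\]

\subsection{The smallest and the largest scale}

\begin{lemma}\label{lem:ends}
Every $f$ satisfies $\cD_1(f)\leq C\,\cE(f,f)$ and $\Var_\mu f\leq N^C\cD_N(f)$.
\end{lemma}

\begin{proof}
The first inequality holds because all single-site conditional probabilities of
$\mu$ are at least $c$. For the second, put $G(\omega)=\E[f\mid\omega]$. The
signs of the free clusters are independent, so
$\E\Var(f\mid\omega)\leq\cD_N(f)$.

Opening an edge inside a cluster does not change $G$. Suppose that $e$ joins two
different clusters $A$ and $B$, with $A$ free. Then $G(\omega\cup\{e\})$ is the
conditional mean of $f$ after the sign of $A$ is replaced by that of $B$. Hence
\[
 \big(G(\omega\cup\{e\})-G(\omega)\big)^2
 \leq\E\big[(f(\sigma^A)-f(\sigma))^2\mid\omega\big].
\]
Theorem~\ref{thm:GJ} gives $\Var G\leq N^C\cD_N(f)$. Add the two parts of the
variance.
\end{proof}

\subsection{Doubling the cluster size}

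\begin{lemma}[Doubling]\label{lem:doubling}
Under the assumptions of Theorem~\ref{thm:criterion},
$\cD_{2k}(f)\leq(N/\delta)^C\cD_k(f)$ for every integer $k\geq1$ and every $f$.
\end{lemma}

\begin{proof}
Call a cluster \emph{large} if it has more than $k$ vertices, and \emph{small}
otherwise.

\paragraph{Step 1: Freezing random clusters.}
Let $t>0$, to be chosen later. Independently of $(\omega,\sigma)$, put each
vertex of $\Lambda$ in a set $S$ with probability $1-e^{-t}$. Let $W$ be the
union of the free clusters that miss $S$. Let $\cF$ record $S$, $W$, and all
edges and spins outside $W$. Given $S$, the event $W=W_0$ requires the edges
leaving $W_0$ to be closed and does not involve the edges inside $W_0$. Thus,
given $\cF$, the edges in $E(W)$ have law $\phi_W$, and their clusters carry
independent uniform signs $s_A$.

In Steps~2 and~3 we fix $\cF$ and write $\omega$ for the configuration on
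$E(W)$. Given $\omega$, regard $f$ as a function of the signs, with Fourier
coefficients
\[
  \hat f_\omega(A_1,\dots,A_j)=\E[f\,s_{A_1}\cdots s_{A_j}\mid\omega,\cF].
\]
Let $I(A)$ be the sum of the squares of all coefficients that involve $A$.
Equivalently,
\[
  I(A)=\tfrac14\,\E\big[(f(\sigma^A)-f(\sigma))^2\mid\omega,\cF\big].
\]
Call a large cluster \emph{accompanied} if $W$ contains another cluster with
more than $k/2$ vertices. Define three functions of $\omega$:
\[
 \mathsf S=\sum_{A\text{ small}}I(A),\qquad
 \mathsf L=\sum_{A\text{ large}}I(A),\qquad
 \mathsf R=\sum_{A\text{ large and accompanied}}I(A).
\]

\paragraph{Step 2: A function that follows the large cluster.}
Put $F(\omega)=\hat f_\omega(\Gamma)$ if $\omega$ has exactly one large cluster
$\Gamma$, and $F(\omega)=0$ otherwise. Then
\begin{equation}\label{eq:L}
  \mathsf L\leq F^2+\mathsf S+\mathsf R .
\end{equation}
Indeed, if there are several large clusters, all are accompanied. If there is
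one, every coefficient in $I(\Gamma)$ other than $\hat f_\omega(\Gamma)$
involves a small cluster.

We claim that for every edge $e$, with $\omega'=\omega\cup\{e\}$,
\begin{equation}\label{eq:increment}
  \big(F(\omega')-F(\omega)\big)^2\leq2\big(\mathsf S(\omega)+\mathsf R(\omega)\big).
\end{equation}
We may assume that $e$ merges two clusters $A,B$ with $|A|\leq|B|$. Merging
multiplies the law of the signs by $1+s_As_B$. Therefore, for any third
cluster $D$,
\[
 \hat f_{\omega'}(A\cup B)=\hat f_\omega(A)+\hat f_\omega(B),\qquad
 \hat f_{\omega'}(D)=\hat f_\omega(D)+\hat f_\omega(A,B,D).
\]
Let $j$ and $j'$ be the numbers of large clusters of $\omega$ and $\omega'$. If
neither equals one, both values of $F$ vanish. Three cases remain.
\begin{itemize}
\item $j=j'=1$. Then $A$ is small. The increment of $F$ is $\hat f_\omega(A)$ if
$B=\Gamma$, and $\hat f_\omega(A,B,\Gamma)$ otherwise. Its square is at most
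$I(A)\leq\mathsf S$.
\item $j'=1$ and $j\in\{0,2\}$. The large cluster of $\omega'$ is $A\cup B$, so
the squared increment is at most $2I(A)+2I(B)$. If $j=0$, both $A$ and $B$ are
small. If $j=2$, both are large and accompanied.
\item $j=1$ and $j'=2$. Then $B\neq\Gamma$ and $|B|>k/2$, so $\Gamma$ is
accompanied. The squared increment is at most $I(\Gamma)\leq\mathsf R$.
\end{itemize}
This proves \eqref{eq:increment}.

\paragraph{Step 3: Using the absence of rigidity.}
Since $W$ is not $\delta$-rigid, $F$ vanishes with $\phi_W$-probability at least
$\delta$. Cauchy--Schwarz gives $(\E_{\phi_W}F)^2\leq(1-\delta)\E_{\phi_W}F^2$,
and hence $\E_{\phi_W}F^2\leq\delta^{-1}\Var_{\phi_W}F$. Apply
Theorem~\ref{thm:GJ} and \eqref{eq:increment}, insert the result into
\eqref{eq:L}, and average over $\cF$. We obtain
\begin{equation}\label{eq:absorb}
  \E\mathsf L\leq\Theta\,(\E\mathsf S+\E\mathsf R),\qquad\Theta=N^C/\delta,
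\end{equation}
where $\Theta$ does not depend on $t$.

\paragraph{Step 4: Absorbing the accompanied clusters.}
Now condition on the full pair $(\omega,\sigma)$ and average over $S$. The free
clusters $A$ lie in $W$ independently, each with probability $e^{-t|A|}$. Thus
$\E\mathsf S\leq\cD_k(f)$ and
\[
 \E\mathsf L=\frac14\,\E\sum_{A\text{ free},\,|A|>k}e^{-t|A|}
 \big(f(\sigma^A)-f(\sigma)\big)^2
 \geq e^{-2tk}\big(\cD_{2k}(f)-\cD_k(f)\big).
\]
Given that a particular large cluster lies in $W$, it is accompanied with
probability at most $Ne^{-tk/2}$. Hence
$\E\mathsf R\leq Ne^{-tk/2}\,\E\mathsf L$.

Choose $t=(2/k)\log(2N\Theta)$. Then \eqref{eq:absorb} gives
$\E\mathsf L\leq2\Theta\,\cD_k(f)$, and so
\[
  \cD_{2k}(f)\leq\big(1+2\Theta(2N\Theta)^4\big)\cD_k(f).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Apply Lemma~\ref{lem:doubling} $\lceil\log_2N\rceil$ times, and use
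Lemma~\ref{lem:ends} at the two ends.
\end{proof}

\section{From Rigid Sets to Markers}\label{sec:markers}

We next show that the large cluster of a rigid set singles out one cluster in
every larger graph.

\begin{definition}[Marker]
An increasing family $\cB$ of subsets of $\Z^d$ is an \emph{$\eps$-marker} on a
finite set $V$ if it contains no set with fewer than two elements and
\[
  \phi_V(\text{exactly one cluster belongs to }\cB)\geq1-\eps .
\]
\end{definition}

Let $U$ be $\delta$-rigid with threshold $k$, and call a cluster large if it has
more than $k$ vertices. For $A\subseteq\Z^d$, define
\[
  q(A)=\phi_{U\setminus A}(\text{there is a large cluster}),\qquad
  \cB_U=\{A:q(A)<1/2\}.
\]
Thus $\cB_U$ consists of the sets whose removal is likely to destroy the large
cluster of $U$.

\begin{theorem}[Rigid sets give markers]\label{thm:marker}
Suppose that $\delta\leq e^{-2d}/2$. Then every member of $\cB_U$ meets $U$, and
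$\cB_U$ is a $(C|V|^5\delta)$-marker on every finite $V\supseteq U$.
\end{theorem}

For independent percolation one could simply restrict the configuration on $V$
to $U$. Here the restriction does not have law $\phi_U$, and there are many
monotone couplings of $\phi_U$ and $\phi_V$. The main point is that the
couplings we need all put the large cluster in the same place.

\begin{proof}
Apply Lemma~\ref{lem:remove} to the family of sets with more than $k$ elements.
It shows that $\cB_U$ is increasing, and that $q(A)\geq1-e^{2d}\delta\geq1/2$
whenever $|A\cap U|\leq1$. So every member of $\cB_U$ has at least two vertices
in $U$. Write $M=|V|$ and $m=|E(V)|\leq dM$.

\paragraph{Step 1: Couplings along explorations.}
An \emph{exploration} $T$ is a rule that queries all edges of $E(V)$ one at a
time. The next edge is determined by the states in $\omega$ of the edges already
queried. Sample $\omega\sim\phi_V$, and let $e_1,\dots,e_m$ be the resulting
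order. Take independent uniform variables $u_1,\dots,u_m\in[0,1]$. Define
$\zeta\subseteq\omega\cap E(U)$ successively, by keeping an edge
$e_i\in\omega\cap E(U)$ exactly when
\begin{equation}\label{eq:ratio}
 u_i\leq\frac{\phi_U(e_i\text{ open}\mid\zeta\text{ on }\{e_1,\dots,e_{i-1}\}\cap E(U))}
 {\phi_V(e_i\text{ open}\mid\omega\text{ on }\{e_1,\dots,e_{i-1}\})}.
\end{equation}
By (P1), the ratio lies in $[1/2,1]$ and is increasing in the earlier values of
$\zeta$. Write $\Prob_T$ for the joint law.

Given the history of both configurations, the denominator in \eqref{eq:ratio} is
the probability that $e_i\in\omega$. So the numerator is the probability that
$e_i\in\zeta$. Consequently $\zeta\sim\phi_U$. More generally, given the joint
history up to a stopping time, $\zeta$ has the law $\phi_U$ conditioned on its
own revealed edges. On the other hand, given $\omega$, the order is fixed and
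$\zeta$ is a decreasing function of $(u_1,\dots,u_m)$. By Harris's inequality,
increasing events for $\zeta$ are positively correlated under
$\Prob_T(\cdot\mid\omega)$.

\paragraph{Step 2: One exploration selects one cluster.}
For a cluster $A$ of $\omega$, put
\[
  a_T(\omega,A)=\Prob_T(\zeta\text{ has a large cluster inside }A\mid\omega).
\]
Let $\theta=1/(100M^2)$. Say that $\omega$ is \emph{good for $T$} if, given
$\omega$, the configuration $\zeta$ has exactly one large cluster with
probability at least $1-\theta$. By Markov's inequality, $\omega$ fails to be
good with probability at most $\delta/\theta$.

Let $\omega$ be good for $T$. Then $\sum_Aa_T(\omega,A)\geq1-\theta$, so some
cluster $\Gamma_T$ has $a_T(\omega,\Gamma_T)\geq1/(2M)$. For every other cluster
$A$, Harris's inequality gives
$a_T(\omega,A)\,a_T(\omega,\Gamma_T)\leq\theta$, so
$a_T(\omega,A)\leq2M\theta$. Summing over these clusters, we find
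\begin{equation}\label{eq:zero-one}
  a_T(\omega,\Gamma_T)\geq0.9,\qquad a_T(\omega,A)\leq0.02\quad(A\neq\Gamma_T).
\end{equation}

\paragraph{Step 3: The selected cluster does not depend on the exploration.}
Call $T$ and $T'$ \emph{adjacent} if, for every $\omega$, their orders are equal
or differ by exchanging two consecutive edges. In that case
\begin{equation}\label{eq:adjacent}
  a_{T'}(\omega,A)\geq\tfrac14\,a_T(\omega,A).
\end{equation}
To see this, note that the two constructions agree before the exchanged pair.
Under $T'$, with conditional probability at least $1/4$, every edge of the pair
that lies in $\omega\cap E(U)$ is kept. This is the largest possible outcome on
the pair. Afterwards both constructions follow the same rule, which is
increasing in the earlier values of $\zeta$. This proves \eqref{eq:adjacent}.
By \eqref{eq:zero-one}, it follows that $\Gamma_T=\Gamma_{T'}$ whenever $\omega$
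is good for both.

Let $T_0$ query the edges in a fixed order. Any exploration $T$ is joined to
$T_0$ by a chain of at most $m(m+1)$ adjacent explorations. Indeed, for
$0\leq j<m$ and $0\leq\ell\leq m$, let $T^{j,\ell}$ follow $T$ for $j$ steps and
then query the remaining edges in the fixed order, with one change. The edge
that $T$ would query next is moved forward by $\ell$ places, or to the front if
fewer places are available. Then $T^{0,0}=T_0$, the explorations $T^{j,\ell}$
and $T^{j,\ell+1}$ are adjacent, $T^{j,m}=T^{j+1,0}$ for $j<m-1$, and
$T^{m-1,m}=T$.

For $v\in V$, let $T_v$ first reveal the cluster $A_v$ of $v$, by querying
exactly the edges that meet it, and then query the other edges. Let $\cG$ be the
event that $\omega$ is good for every exploration in the $M$ chains from $T_0$
to the $T_v$. Then
\[
  \phi_V(\cG^{\mathsf c})\leq Mm(m+1)\,\delta/\theta\leq CM^5\delta .
\]
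On $\cG$, all the clusters $\Gamma_{T_v}$ coincide. Call this cluster $\Gamma$.

\paragraph{Step 4: Identifying the selected cluster.}
Fix $v$, and stop $T_v$ when $A_v$ has been revealed. All edges leaving $A_v$
are closed in $\zeta$. By Step~1 and (P2), given the history, $\zeta$ has a
large cluster outside $A_v$ with probability $q(A_v)$. Let $Y$ be the event that
$\zeta$ has a large cluster inside $A_v$. It is determined by the history.

On $Y\cap\{q(A_v)\geq1/2\}$, there is a second large cluster with conditional
probability at least $1/2$. On $Y^{\mathsf c}\cap\{q(A_v)<1/2\}$, there is no
large cluster with conditional probability at least $1/2$. Since $U$ is
$\delta$-rigid,
\[
  \Prob_{T_v}\big(Y\,\triangle\,\{A_v\in\cB_U\}\big)\leq2\delta .
\]
By \eqref{eq:zero-one}, for $\omega\in\cG$ the indicator of $Y$ equals the
indicator of $A_v=\Gamma$ with conditional probability at least $0.9$. Hence
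\[
 \phi_V\Big(\cG\cap\big(\{A_v=\Gamma\}\,\triangle\,\{A_v\in\cB_U\}\big)\Big)\leq3\delta .
\]
Take a union bound over $v$. With probability at least $1-CM^5\delta$, the
cluster $\Gamma$ is the only one in $\cB_U$.
\end{proof}

\section{Counting Markers}\label{sec:count}

Throughout this section, $\cB_1,\dots,\cB_m$ are $\eps$-markers on a set $V$
with $|V|=M\geq m$, and $r_i=r_{\cB_i}$. For $J\subseteq\{1,\dots,m\}$, a
\emph{$J$-cluster} is a cluster that belongs to $\cB_j$ for some $j\in J$. We
write $i$-cluster when $J=\{i\}$.

\begin{definition}[Separable markers]
An index $i\notin J$ is \emph{$\eta$-separable from $J$} if, with
$\phi_V$-probability at least $\eta$, no cluster is both an $i$-cluster and a
$J$-cluster.
\end{definition}

\begin{theorem}[Separable markers need room]\label{thm:count}
Suppose that $m\geq2^{-d}M$ and $\eta\in(0,1]$. If every $i$ is $\eta$-separable
from $\{j:j<i\}$ and $\eta$-separable from $\{j:j>i\}$, then
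$\eps\geq c\,(\eta/M)^4$.
\end{theorem}

Separating all the markers at once is an event of exponentially small
probability, on which the bound $\eps$ gives no information. We use a monotone
dynamics to control each marker by a comparison that involves only its own
separation event.

\subsection{Locking one marker}

For $A\subseteq V$, let $\Phi_J(A;\xi)$ be the union of the $J$-clusters of
$\omega^{V\setminus A}(\xi)$. Because markers are increasing families,
\begin{equation}\label{eq:monotone}
  \Phi_J(A;\xi)\text{ is increasing in $J$ and decreasing in $A$}.
\end{equation}

\begin{lemma}[Locking]\label{lem:lock}
Let $i$ be $\eta$-separable from $J$. With independent copies $\xi_t,\xi'_t$ of
$\xi$, define
\[
  X_0=\varnothing,\qquad Y_t=\Phi_J(X_{t-1};\xi_t),\qquad
  X_t=\Phi_{\{i\}}(Y_t;\xi'_t).
\]
Call $X$ \emph{locked} if $X\neq\varnothing$ and $r_i(V\setminus X)\leq1/2$. If
$T\geq1$ is an integer and $\gamma=8TM^2\sqrt\eps\leq\eta/2$, then
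\[
  \Prob(X_T\text{ is not locked})\leq(1-\eta/2)^T+T\gamma .
\]
\end{lemma}

\begin{proof}
We compare $(X_t)$ with a chain that is almost stationary for $\phi_V$.

\paragraph{Step 1: Regular configurations.}
Let $\cU$ be the event that for every $j$ there is exactly one $j$-cluster
$\Gamma_j$, and that $r_j(V\setminus\Gamma_j)\leq\sqrt\eps$. By (P2), the
expectation of $\sum_{A\text{ a $j$-cluster}}r_j(V\setminus A)$ is the expected
number of $j$-clusters that are not the only $j$-cluster. This is at most
$M\eps$. Markov's inequality and a union bound give
\[
  \phi_V(\cU^{\mathsf c})\leq m(\eps+M\sqrt\eps)\leq2M^2\sqrt\eps .
\]

\paragraph{Step 2: An almost stationary chain.}
For an index set $K$, let $A_K(\omega)$ be the union of the $K$-clusters of
$\omega$. Let $R_K$ be the Markov kernel that keeps these clusters and resamples
the configuration on $V\setminus A_K(\omega)$ from
$\phi_{V\setminus A_K(\omega)}$. Let $R_K^*$ do the same, conditioned on
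creating no new $K$-cluster. By (P2), $R_K^*$ samples from $\phi_V$ conditioned
on $A_K$ and the edges inside it, so it preserves $\phi_V$. For $\omega\in\cU$,
Lemma~\ref{lem:remove} bounds the total-variation distance between
$R_K(\omega,\cdot)$ and $R^*_K(\omega,\cdot)$ by
\[
  \sum_{j\in K}r_j\big(V\setminus A_K(\omega)\big)
  \leq\sum_{j\in K}r_j(V\setminus\Gamma_j)\leq M\sqrt\eps .
\]
Start from $\omega_0\sim\phi_V$ and apply $R_J,R_{\{i\}},R_J,\dots$ to obtain
$\omega_1,\dots,\omega_{2T}$. Coupling with the stationary chain that uses the
starred kernels shows that the event
$\mathcal H=\{\omega_s\in\cU\text{ for all }s\leq2T\}$ satisfies
\[
  \Prob(\mathcal H^{\mathsf c})\leq(2T+1)\,2M^2\sqrt\eps+2TM\sqrt\eps\leq\gamma .
\]

\paragraph{Step 3: Comparing the two chains.}
Couple the chains so that $Y_1=A_J(\omega_0)$. At each later half-step, use the
same fresh configuration in both whenever they resample the same set. In
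particular, $X_1$ is the union of the $i$-clusters of $\omega_1$ outside
$A_J(\omega_0)$.

Work on $\mathcal H$. If no cluster of $\omega_0$ is both an $i$-cluster and a
$J$-cluster, then the $i$-cluster of $\omega_1$ is not among the kept clusters,
so $X_1\neq\varnothing$. Hence
\begin{equation}\label{eq:leave}
  \Prob(X_1\neq\varnothing)\geq\eta-\gamma\geq\eta/2 .
\end{equation}

Suppose next that $X_1\neq\varnothing$. We show by induction that
$X_t=\Gamma_i(\omega_{2t-1})$ and that $X_t$ is not a $J$-cluster, for
$1\leq t\leq T$. For $t=1$, both statements follow from uniqueness in
$\omega_1$, since the $J$-clusters of $\omega_0$ were kept. Assume them for some
$t<T$. Then $\omega_{2t}$ keeps $X_t$, and all its $J$-clusters lie outside
$X_t$, so $Y_{t+1}=A_J(\omega_{2t})$. The only $i$-cluster of $\omega_{2t}$ is
$X_t$, which is not kept in the next step. Therefore $X_{t+1}$ is the
$i$-cluster of $\omega_{2t+1}$, and by uniqueness it is not a $J$-cluster.

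Since $\omega_{2t-1}\in\cU$ and $\sqrt\eps\leq1/2$, each $X_t$ is locked. Thus
\begin{equation}\label{eq:stay}
 \Prob\big(X_1\neq\varnothing,\text{ and $X_t$ is not locked for some }1\leq t\leq T\big)\leq\gamma .
\end{equation}

\paragraph{Step 4: Repeated attempts.}
The process $(X_t)$ is a time-homogeneous Markov chain. By \eqref{eq:leave}, it
stays at $\varnothing$ until time $T$ with probability at most $(1-\eta/2)^T$.
By \eqref{eq:stay}, for each $s<T$, the probability that $X_s=\varnothing$,
$X_{s+1}\neq\varnothing$, and $X_T$ is not locked is at most $\gamma$. Summing
over $s$ proves the lemma.
\end{proof}

\subsection{Transferring the markers one at a time}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Fix $\alpha\in(0,1/16]$, depending only on $d$, such that
\begin{equation}\label{eq:alpha}
  \log\frac1{2\sqrt\alpha}>d\,2^{d+2}.
\end{equation}
Let $T=\lceil(2/\eta)\log(2/\alpha)\rceil$. Suppose that $\eps<c(\eta/M)^4$,
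with $c$ small enough that $T\gamma=8T^2M^2\sqrt\eps\leq\alpha/2$. Then
$\gamma\leq\eta/2$, and the bound in Lemma~\ref{lem:lock} is at most $\alpha$.
We derive a contradiction.

For each $x\in\{0,\dots,m\}$, use the same variables $\xi_t,\xi'_t$ to define
\[
 P^x_0=\varnothing,\qquad
 Q^x_t=\Phi_{\{j>x\}}(P^x_{t-1};\xi_t),\qquad
 P^x_t=\Phi_{\{j\leq x\}}(Q^x_t;\xi'_t).
\]
By \eqref{eq:monotone} and induction on $t$,
\begin{equation}\label{eq:nested}
  P^0_T\subseteq P^1_T\subseteq\dots\subseteq P^m_T\subseteq V .
\end{equation}
We show that every increment is large on average. Fix $i\in\{1,\dots,m\}$.

\paragraph{The chain with $x=i$.}
Run the chain of Lemma~\ref{lem:lock} with $J=\{j>i\}$ and the pairs
$(\xi_t,\xi'_t)$. By \eqref{eq:monotone}, $Y_t\supseteq Q^i_t$ and
$X_t\subseteq P^i_t$ for all $t$. With probability at least $1-\alpha$,
therefore,
\begin{equation}\label{eq:after}
  1-r_i(V\setminus P^i_T)\geq1/2 .
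\end{equation}

\paragraph{The chain with $x=i-1$.}
Run the chain of Lemma~\ref{lem:lock} with $J=\{j<i\}$ and the pairs
$(\xi'_t,\xi_{t+1})$. Starting from $X_0=\varnothing\subseteq Q^{i-1}_1$,
induction gives $Y_t\supseteq P^{i-1}_t$ and $X_t\subseteq Q^{i-1}_{t+1}$. Hence
\[
 \E\big[1-r_i(V\setminus P^{i-1}_T)\big]
 \leq\E\big[1-r_i(V\setminus Y_T)\big]
 =\Prob(X_T=\varnothing)\leq\alpha .
\]
With probability at least $1-\sqrt\alpha$, therefore,
\begin{equation}\label{eq:before}
  1-r_i(V\setminus P^{i-1}_T)\leq\sqrt\alpha .
\end{equation}

\paragraph{The volume bound.}
Both \eqref{eq:after} and \eqref{eq:before} hold with probability at least
$1/2$. When they do, Lemma~\ref{lem:remove} gives
$|P^i_T\setminus P^{i-1}_T|\geq\frac1{2d}\log\frac1{2\sqrt\alpha}$. Summing over
$i$ and using \eqref{eq:nested} and \eqref{eq:alpha}, we obtain
\[
  M\geq\sum_{i=1}^m\E\big|P^i_T\setminus P^{i-1}_T\big|
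  \geq\frac m{4d}\log\frac1{2\sqrt\alpha}>2^dm\geq M .
\]
This is the desired contradiction.
\end{proof}

\section{Applying the Theory: The Critical Ising Model}\label{sec:critical}

\subsection{Translation invariance excludes rigid sets}

\begin{proposition}[No rigid sets]\label{prop:no-rigid}
Let $1/(4d)\leq\beta<\beta_c$ and $N\geq2$. No subset of $\Lambda_N$ is
$(N\chi(\beta))^{-C}$-rigid.
\end{proposition}

\begin{proof}
Write $\chi=\chi(\beta)$ and put
\[
  L=2N+\lceil4(2N+1)^d\chi\rceil\leq(N\chi)^C .
\]
Let $U\subseteq\Lambda_N$ be $\delta$-rigid. We show that
$\delta\geq cL^{-13d}$, which proves the proposition. Assume otherwise, with $c$
sufficiently small.

For $x\in\Z^d$, let $\cB_x=\cB_{U+x}$, which is the translate of $\cB_U$ by $x$.
By Theorem~\ref{thm:marker}, every member of $\cB_x$ meets $U+x$. Also, $\cB_x$
is an $\eps$-marker, with $\eps=CL^{5d}\delta$, on every $V$ with
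$U+x\subseteq V\subseteq\Lambda_{4L}$.

\paragraph{Step 1: One marker is separable.}
Work under $\phi_{\Lambda_{4L}}$. With probability at least $3/4$, each
$x\in\Lambda_{3L}$ has exactly one cluster $\Gamma_x\in\cB_x$. By Markov's
inequality and the choice of $L$, with probability at least $3/4$ every cluster
that meets $\Lambda_N$ has fewer than $L-2N$ vertices.

Suppose that both events hold. Since $\Gamma_0$ meets $\Lambda_N$, it is
contained in $\Lambda_{L-N}$. Since $\Gamma_x$ meets $\Lambda_N+x$, the set
\[
  \{x\in\Lambda_{3L}:\Gamma_x=\Gamma_0\}
\]
is contained in $\Lambda_L$. It contains $0$, so it has a last element in the
lexicographic order $\prec$. By averaging, there is a deterministic
$z\in\Lambda_L$ such that, with probability at least $\eta=1/(2|\Lambda_L|)$,
\begin{equation}\label{eq:separate}
 \text{no cluster lies in $\cB_z\cap\cB_y$ for any $y\in\Lambda_{3L}$ with $y\succ z$.}
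\end{equation}

\paragraph{Step 2: Every marker is separable.}
Let $V=\Lambda_{2L}$, and consider the markers $\cB_x$, $x\in\Lambda_L$, in
lexicographic order. Fix $x\in\Lambda_L$. Translation by $z-x$ preserves the
order, maps $V$ into $\Lambda_{4L}$, and maps $\Lambda_L$ into $\Lambda_{3L}$.
The event \eqref{eq:separate} is decreasing, so by the monotone coupling its
probability does not decrease when $\Lambda_{4L}$ is replaced by $V+z-x$.
Translating back, $x$ is $\eta$-separable under $\phi_V$ from all later indices.
Using the first element in Step~1 in place of the last, it is also
$\eta$-separable from all earlier indices.

\paragraph{Step 3: Counting.}
We have $2^{-d}|V|\leq|\Lambda_L|\leq|V|$. Theorem~\ref{thm:count} gives
\[
  CL^{5d}\delta=\eps\geq c\,(\eta/|V|)^4\geq cL^{-8d}.
\]
This contradicts the assumption on $\delta$.
\end{proof}

\subsection{Finite volumes}

\begin{theorem}[Quasi-polynomial mixing up to the critical point]\label{thm:finite}
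For every $d\geq3$ there is a constant $C$ with the following property. Let
$\Lambda\subset\Z^d$ have $N\geq2$ vertices, let $h:\Lambda\to\{0,\dots,2d\}$,
and let $0\leq\beta\leq\beta_c$. Then, for every $\tau\in(0,1/2)$,
\[
  \CPI\leq N^{C\log N},\qquad
  t_{\mathrm{mix}}(\tau)\leq N^{C\log N}\log(1/\tau).
\]
In particular, these bounds hold at $\beta=\beta_c$ with free and with plus
boundary conditions.
\end{theorem}

\begin{proof}
The Poincar\'e constant of a product chain is the largest constant of its
factors. We may therefore assume that $\Lambda$ is connected and, after a
translation, that $\Lambda\subseteq\Lambda_N$. For $1/(4d)\leq\beta<\beta_c$,
Proposition~\ref{prop:no-rigid} and Theorem~\ref{thm:criterion} give
\begin{equation}\label{eq:chi-bound}
  \CPI\leq\big(N\chi(\beta)\big)^{C\log N}.
\end{equation}
For $\beta\leq1/(4d)$, the same bound holds because $\CPI\leq2$.

Now let $\beta\leq\beta_c$ be arbitrary and put $\beta'=(1-1/N)\beta$. Then
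$\beta_c-\beta'\geq\beta_c/N$, so Theorem~\ref{thm:chi} gives
$\chi(\beta')\leq CN^2$. The Hamiltonian is bounded in absolute value by $3dN$.
Hence the measures at $\beta$ and $\beta'$ have densities with respect to each
other between $c$ and $C$, and their variances and Dirichlet forms are
comparable up to constants. Applying \eqref{eq:chi-bound} at $\beta'$ proves the
bound on $\CPI$. The mixing bound follows from \eqref{eq:mix}.
\end{proof}

\subsection{Infinite volume and annealing}

For $\beta<\beta_c$, let $\operatorname{gap}(\beta)$ be the spectral gap of
Glauber dynamics on $\Z^d$ in $L^2$ of the unique Gibbs measure.

\begin{theorem}[Near-critical spectral gap]\label{thm:infinite}
For every $d\geq3$ there is a constant $C$ such that, for all
$0\leq\beta<\beta_c$,
\[
  \operatorname{gap}(\beta)\geq\exp\Big(-C\log^2\frac1{\beta_c-\beta}\Big).
\]
\end{theorem}

Appendix~\ref{app:infinite} derives this from the plus-boundary case of
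Theorem~\ref{thm:finite}.

Finally, consider the annealing algorithm of \cite{HJLWZ26}. Let $\pi_s$ be the
measure $\mu$ at inverse temperature $s\beta$, and let $P_s$ be the heat-bath
update for $\pi_s$ at a uniformly random site. The algorithm starts from the
uniform law $\pi_0$ and applies $P_{t/T}$ at each ring $t\in[0,T]$ of a Poisson
clock of rate one.

\begin{corollary}[Annealing to the critical point]\label{cor:annealing}
In the setting of Theorem~\ref{thm:finite}, the path $(\pi_s)_{s\in[0,1]}$ has
action $\mathcal A\leq N^{C\log N}$. After $T$ expected updates, the output law
$\nu_T$ satisfies $D_{\mathrm{KL}}(\pi_1\|\nu_T)\leq N^{C\log N}/T$.
\end{corollary}

\begin{proof}
It is shown in \cite{HJLWZ26} that
$D_{\mathrm{KL}}(\pi_1\|\nu_T)\leq\mathcal A/(4T)$ and that
\[
 \mathcal A\leq\int_0^1K_s\,\|\partial_s\log\pi_s\|^2_{L^2(\pi_s)}\,ds,
\]
where $K_s$ is the Poincar\'e constant of $P_s$. Theorem~\ref{thm:finite} gives
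$K_s\leq N\cdot N^{C\log N}$, and $|\partial_s\log\pi_s|\leq CN$.
\end{proof}

\appendix
\section{Omitted Proofs}\label{app:infinite}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
We follow the argument of Martinelli and Olivieri~\cite{MO94} and keep track of
its dependence on $\chi=\chi(\beta)$. Let $\mu_\infty$ be the infinite-volume
Gibbs measure. Let $b_L$ be the mean of $\sigma_0$ in $\Lambda_L$ with plus
boundary conditions.

\paragraph{Step 1: Spatial decay.}
Put $R=\lceil2d\chi\rceil$. For some $r\in\{1,\dots,R\}$, the sum of
$\langle\sigma_0\sigma_x\rangle_\beta$ over $\|x\|_\infty=r$ is at most
$\chi/R$. For $L>r$, the Simon--Lieb inequality, in the form used in
\cite{DT16}, gives
\[
 b_L\leq\beta\sum_{\substack{x\in\Lambda_r,\ y\notin\Lambda_r\\ x\sim y}}
 \langle\sigma_0\sigma_x\rangle_\beta\;b_{L-r-1}
 \leq\frac{d\chi}{2R}\,b_{L-r-1}\leq e^{-1}b_{L-r-1}.
\]
Hence $b_L\leq e^{1-L/\ell}$ for all $L$, where $\ell=R+1\leq C\chi$.

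\paragraph{Step 2: A recursion in time.}
Use the standard monotone coupling of the heat-bath dynamics. Let $\sigma^+(t)$
start from the all-plus configuration, and let $\sigma^\circ(t)$ start from
$\mu_\infty$. Put $\rho(t)=\E\,\sigma^+_0(t)$. By symmetry, $\rho(t)$ is the
probability that the chains started from all plus and from all minus disagree at
a given site at time $t$. Also
$\rho(t)=\E[\sigma_0^+(t)-\sigma_0^\circ(t)]$. We claim that
\begin{equation}\label{eq:MO}
  \rho(2t)\leq2|\Lambda_L|\,\rho(t)^2+2b_L .
\end{equation}

With probability at most $|\Lambda_L|\rho(t)$, the configurations $\sigma^+(t)$
and $\sigma^\circ(t)$ differ somewhere in $\Lambda_L$. Given this, their
expected difference at the origin at time $2t$ is at most $2\rho(t)$. Otherwise,
during $[t,2t]$ both chains lie between the two chains on $\Lambda_L$ with minus
and with plus boundary conditions that start from $\sigma^\circ(t)$. The law of
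this starting point lies stochastically between the two corresponding
equilibrium measures. So these two chains differ at the origin by at most
$2b_L$ in expectation. This proves \eqref{eq:MO}.

Suppose that $\rho(t)\leq e^{-a}$ with $a\geq1$. Taking
$L=\lceil\ell(2a+1)\rceil$ in \eqref{eq:MO} gives
\begin{equation}\label{eq:square}
  \rho(2t)\leq(C_1\ell a)^d\,e^{-2a},
\end{equation}
for a constant $C_1\geq1$ that depends only on $d$.

\paragraph{Step 3: Starting the recursion.}
Choose $a_0$ with $2\leq a_0\leq C\log(2\ell)$ and
$d(\log(C_1\ell a_0)+1)\leq a_0/2$. Let $L_0=\lceil\ell(a_0+2)\rceil$, so that
$b_{L_0}\leq e^{-a_0-1}$. By Theorem~\ref{thm:finite}, the chain on
$\Lambda_{L_0}$ with plus boundary conditions is within total-variation distance
$e^{-a_0}/4$ of equilibrium at some time
\[
  t_0\leq\exp\big(C\log^2(2\chi)\big).
\]
Started from all plus, it dominates $\sigma^+$. Hence
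$\rho(t_0)\leq b_{L_0}+e^{-a_0}/2\leq e^{-a_0}$.

Define $a_{j+1}=2a_j-d\log(C_1\ell a_j)$. As long as the earlier terms are at
least one, we have $a_j\leq2^ja_0$ and
\[
 2^{-j}a_j\geq a_0-d\sum_{s\geq0}2^{-s-1}\big(\log(C_1\ell a_0)+s\big)\geq a_0/2\geq1 .
\]
By induction, $a_j\geq2^j$ for all $j$. Iterating \eqref{eq:square} gives
$\rho(2^jt_0)\leq e^{-2^j}$.

\paragraph{Step 4: The spectral gap.}
Let $(H_t)$ be the semigroup of the dynamics. For a function $f$ of finitely
many spins, the monotone coupling gives
$\|H_tf-\E_{\mu_\infty}f\|_\infty\leq C_f\,\rho(t)$, with $C_f$ depending only
on $f$. By Step~3, the spectral measure of $f-\E_{\mu_\infty}f$ has no mass
below $1/t_0$. Such functions $f$ are dense in $L^2(\mu_\infty)$, so
$\operatorname{gap}(\beta)\geq1/t_0$. Theorem~\ref{thm:chi} completes the proof.
\end{proof}

\end{document}
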